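\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\theoremstyle{definition}
\newtheorem{rem}{REMARK}
\numberwithin{equation}{section}

\newcommand{\infspec}{\operatorname{inf\,spec}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\hh}{\mathfrak h}
\newcommand{\tf}{\mathfrak t}
\newcommand{\qf}{\mathfrak q}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\la}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\as}{\sqrt{\alpha}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bA}{\mathbf A}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The binding threshold in non-relativistic QED]{The binding threshold in
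non-relativistic QED at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spinless Pauli-Fierz Hamiltonian with a short-range potential well
$\be V$, without the dipole approximation. For every value of the coupling
constant $\al$ we show that a ground state exists if and only if $\be$ exceeds a
strictly positive threshold $\be_c(\al)$, which lies below the threshold $\be_0$
of $p^2+\be V$. We prove that $\al\be_c(\al)\to\be_0/M$ as $\al\to\infty$, with an
explicit constant $M$. The effective mass is shown to exist and to be finite for
all $\al$, and to be asymptotic to $M\al$ times the bare mass. The constant $M$
is smaller than the dipole approximation predicts.
\end{abstract}

\maketitle

\section{INTRODUCTION}

A charged particle carries a cloud of photons, which makes it heavier and
therefore easier to trap. Let $V\le0$ be a short-range potential and let $\be_0$
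be the depth beyond which $p^2+\be V$ has a bound state. One speaks of enhanced
binding if the particle coupled to the photon field has a ground state for some
$\be<\be_0$.

Hiroshima and Spohn \cite{HS} discovered this effect in the dipole approximation,
for large values of the fine structure constant $\al$. Hainzl, Vougalter and
Vugalter \cite{HVV} proved it for the full Pauli-Fierz operator and small $\al$.
They left two questions open: whether there is a range of $\be>0$ without a
ground state, and how binding behaves when $\al$ becomes large. Their theorem was
extended and made quantitative for small $\al$ in \cite{CVV,CEH,BLV}, and
K\"onenberg and Matte \cite{KM} proved enhanced binding for all $\al$, for a
particle with spin. Absence of binding has been shown for small $\al$ by Benguria
and Vugalter \cite{BV}, and in the dipole approximation by Hiroshima, Spohn and
Suzuki \cite{HSS}.

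Both questions are tied to the effective mass, which is well understood for small
$\al$ \cite{BCFS,FP}. Futakuchi \cite{F2} recently obtained lower bounds on it for
all $\al$. At fixed cutoff they grow like $\as$. He points out that the true rate
is open, and that no upper bound is known for general $\al$.

In this paper we answer the first question for every $\al$, including the
behavior at the threshold itself. We answer the second by computing the exact
asymptotics of the threshold and of the effective mass as $\al\to\infty$. Although
the particle is then confined to a tiny region inside its cloud, the dipole
approximation gives the wrong leading coefficient.

\section{MAIN RESULTS}

We use the model and the units of \cite{HVV}; in particular the bare mass is
$\frac12$. On $L^2(\R^3)\otimes\F$, with $\F$ the photon Fock space, let
\begin{equation}
T=(p+\as A(x))^2+H_f,\qquad {\bf H}_\be=T+\be V(x),
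\end{equation}
where $p=-i\nabla_x$, $H_f=d\Gamma(|k|)$, and
\[
A(x)=\sum_{\lambda=1,2}\int_{|k|\le\la}\frac{\eps_\lambda(k)}{2\pi|k|^{1/2}}
\big[a_\lambda(k)e^{ikx}+a^*_\lambda(k)e^{-ikx}\big]dk .
\]
The cutoff $\la>0$ is arbitrary and fixed. We put
\begin{equation}\label{const}
\kappa=\frac{2\la}{3\pi},\qquad \nu=\frac{2\la^3}{9\pi},\qquad
M=\frac{8\la}{3\pi}\cdot\frac{4\la^2+90}{9\la^2+90}.
\end{equation}

Let $P_f=d\Gamma(k)$. Conjugation with $e^{iP_f\cdot x}$ and a Fourier transform
in $x$ turn $T$ into the direct integral of the operators
\[
T_P=(P-P_f+\as A(0))^2+H_f ,\qquad P\in\R^3 .
\]
Set $E(P)=\infspec T_P$ and $\Sigma=\infspec T$. The function $E$ is radial. It
is continuous because $E(P)-P^2$ is concave. The vacuum as a trial state gives
$\Sigma\le\al\la^2/\pi$. Our first result concerns the free particle.

\begin{thm}[Energy-momentum relation]\label{t1}
{\rm(a)} For every $\al>0$ the limit
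$1/\mu(\al)=\lim_{P\to0}(E(P)-\Sigma)/P^2$ exists, and for all $P$
\begin{equation}\label{disp}
\frac{P^2}{1+4\big(\sqrt{\kappa\al}+\sqrt{E(P)}\big)^2}\le E(P)-\Sigma\le
\frac{P^2}{\mu(\al)} .
\end{equation}
Moreover $1\le\mu(\al)\le1+4(\sqrt{\kappa\al}+\sqrt\Sigma)^2$.

{\rm(b)} As $\al\to\infty$ we have $\Sigma=3\sqrt{\nu\al}+O(\al^{2/5})$ and
$\mu(\al)/\al\to M$. More precisely, for every $\delta\in(0,1)$ there is $r>0$
such that for all large $\al$ and all $|P|\le r\al^{3/4}$
\begin{equation}\label{sharp}
(1-\delta)\frac{P^2}{M\al}\le E(P)-\Sigma\le(1+\delta)\frac{P^2}{M\al}.
\end{equation}
\end{thm}

The number $\mu(\al)$ is the ratio of the effective mass to the bare mass.

\begin{rem}
In the dipole approximation this ratio is $1+4\kappa\al$ \cite{HSS}, whereas
$M/(4\kappa)$ lies strictly between $\frac49$ and $1$. The reason is visible in
the proof. The particle oscillates in its cloud with an amplitude of order
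$\al^{-1/4}$. The diamagnetic response of this oscillator to the magnetic field
of the moving cloud contributes to the mass at the leading order.
\end{rem}

Now let $V\in L^{3/2}(\R^3)$ with $V\le0$, $V\not\equiv0$ and $V(x)\to0$ as
$|x|\to\infty$. We write $W=-V$ and define ${\bf H}_\be$, $\be\ge0$, as a form
sum. The threshold of the Schr\"odinger operator is
\begin{equation}\label{b0}
\be_0=\inf_{u\in C_0^\infty}\frac{\|\nabla u\|^2}{\int W|u|^2}>0 .
\end{equation}

\begin{thm}[Binding threshold]\label{t2}
{\rm(a)} For every $\al>0$ there is a number $\be_c(\al)$ such that ${\bf H}_\be$
has a ground state if and only if $\be>\be_c(\al)$. It satisfies
\begin{equation}\label{bounds}
\frac{\be_0}{(1+4\sqrt\Sigma)^2+16\kappa\al}\le\be_c(\al)<\be_0 .
\end{equation}

{\rm(b)} $\displaystyle\lim_{\al\to\infty}\al\,\be_c(\al)=\be_0/M$.
\end{thm}

\begin{rem}
As $\al\to0$, the lower bound in \eqref{bounds} gives $\be_c/\be_0\to1$, the
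result of \cite{BV}, now uniformly in $V$. Part (b) shows that every well binds
once $\al$ is large, and it locates the transition for shallow wells. The
inequality $\be_c<\be_0$ is the spinless counterpart of \cite{KM} and follows the
idea of \cite{CVV}; we include a short proof. We do not prove that $\be_c$ is
monotone in $\al$, and our arguments do not cover spin.
\end{rem}

Besides standard facts, such as the diamagnetic inequality and the IMS formula,
we use two results from the literature. Both hold for all $\al$ and $\la$.

\begin{enumerate}
\item[(I)] If $\infspec{\bf H}_\be<\Sigma$, then ${\bf H}_\be$ has a ground state
\cite[Theorem 2.1]{GLL}.
\item[(II)] $T_0$ has a ground state \cite[Theorem 2]{HaS}. It is unique, and
after conjugation with $i^N$, where $N$ is the number operator, it can be chosen
strictly positive in the Schr\"odinger representation of $\F$
\cite[Theorem 3.5, Corollary 3.6]{Hi}.
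\end{enumerate}

\section{PROOF OF THEOREM \ref{t1}}

We identify the one-photon space with the space $\hh$ of fields
$f\in L^2(\R^3;\mathbb C^3)$ with $k\cdot f(k)=0$. We call $f$ real if
$f(-k)=\overline{f(k)}$; imaginary parts of vectors in $\hh$ refer to this notion.
Put $\om=|k|$ and $\partial_jf=-ik_jf$. We call $f$ \emph{regular} if it is real,
vanishes for $|k|>\la$, and $\om^{-1/2}f\in\hh$. For $e\in\R^3$ let
\[
g_e(k)=\frac{1_{|k|\le\la}}{2\pi|k|^{1/2}}\Big(e-\frac{(k\cdot e)k}{k^2}\Big),
\]
and write $g_1,g_2,g_3$ for the coordinate directions. With
$\vp(f)=a(f)+a^*(f)$ we have $A_j(x)=\vp(e^{-ikx}g_j)$. Furthermore
\begin{equation}
\sum_j\partial_jg_j=0,\qquad (g_i,\om^ng_j)=c_n\delta_{ij},\qquad
c_n=\frac{2\la^{n+2}}{3\pi(n+2)}\quad(n\ge-1).
\end{equation}
Thus $\kappa=c_{-1}$ and $\nu=c_1$. With $\lambda_*=c_1/(c_3+6c_1)$ one finds
\begin{equation}\label{M}
\tfrac14M=c_{-1}-\lambda_*c_1=c_{-1}-2\lambda_*c_1+\lambda_*^2(c_3+6c_1).
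\end{equation}
Even and odd functions of $k$ are orthogonal; we refer to this as parity.

Let $\Pi(f)=i(a^*(f)-a(f))$. If $f_1,\dots,f_m$ are regular and the vectors
$\om^{-1/2}f_n$ are orthonormal, then $\om\ge\sum_n|f_n)(f_n|$, and hence
\begin{equation}\label{hf}
H_f\ge\sum_na^*(f_n)a(f_n)
=\tfrac14\sum_n\big(\vp(f_n)^2+\Pi(f_n)^2-2\|f_n\|^2\big).
\end{equation}
Constants $C$ may depend on $\la$ and on fixed auxiliary functions, but not on
$\al$.

\subsection{Amplitude and phase}\label{s31}

In the Schr\"odinger representation $\F$ is the $L^2$ space of a Gaussian
measure. The $\vp(f)$ with real $f$ are random variables with covariance
$(f,f')$. Let $D$ be the $\hh$-valued gradient, $D\vp(f)=f$. Then
$a(f)\psi=(f,D\psi)$, and the form of $H_f$ is $\int\|\om^{1/2}D\psi\|^2$. The
operator $d_j=-iP_{f,j}=d\Gamma(\partial_j)$ is a derivation with
$d_j\vp(f)=\vp(\partial_jf)$. So $X_j=d_j+2\as\,a(g_j)$ is a real derivation, with
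\begin{equation}\label{X}
X_j\vp(f)=\vp(\partial_jf)+2\as\,(g_j,f).
\end{equation}
The operator $L_j=X_j-\as\,\vp(g_j)$ is real and skew-symmetric.

We conjugate $T_P$ with $i^N$, which replaces $a$ by $-ia$. Its form becomes
\begin{equation}\label{form}
\tf_P[\psi]=\sum_j\|(L_j+iP_j)\psi\|^2+\int\|\om^{1/2}D\psi\|^2
\end{equation}
on $\Q=\mathcal D(|P_f|)\cap\mathcal D(H_f^{1/2})$. The polynomials in variables
$\vp(f)$, with $f$ real and compactly supported, are a form core. We denote by
$\Phi>0$ the normalized ground state from (II), and we write
$\av F=\int F\Phi^2$.

\begin{lem}\label{l1}
We have $\Sigma=E(0)$, the first inequality in \eqref{disp} holds, and
\begin{equation}\label{sub}
E(nP)-\Sigma\le n^2\big(E(P)-\Sigma\big),\qquad n=1,2,\dots
\end{equation}
\end{lem}

The function $\psi_n$ in the proof was used in \cite{F1}, for an electron in a
classical magnetic field.

\begin{proof}
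Let $\psi$ be a normalized polynomial. It vanishes only on a null set. Put
\[
R=|\psi|,\qquad Y_j=R\Big(P_j+\Im\frac{X_j\psi}{\psi}\Big),\qquad
Z=R\,\Im\frac{D\psi}{\psi},\qquad \psi_n=R\Big(\frac\psi R\Big)^n .
\]
Both $R$ and $\psi_n$ are Lipschitz functions of $\psi$, so they belong to $\Q$.
The chain rule gives
\[
(L_j+inP_j)\psi_n=(\psi/R)^n(L_jR+inY_j),\qquad D\psi_n=(\psi/R)^n(DR+inZ).
\]
Therefore
\begin{equation}\label{split}
\tf_{nP}[\psi_n]=\tf_0[R]+n^2J,\qquad J=\int\big(|Y|^2+\|\om^{1/2}Z\|^2\big).
\end{equation}
For $n=1$ this shows $E(P)\ge E(0)$, so that $\Sigma=E(0)$. It also shows
$J\le\tf_P[\psi]-\Sigma$. Since $\tf_0[R]\ge\Sigma$, we get
$\tf_{nP}[\psi_n]-\Sigma\le n^2(\tf_P[\psi]-\Sigma)$, which proves \eqref{sub}.

Next, $\partial_j$ is real and skew-symmetric on $\hh$, so
\[
(\psi,d_j\psi)=\int\big(DR+iZ,\partial_j(DR+iZ)\big)=2i\int(DR,\partial_jZ).
\]
As $\int RY_j=P_j+\Im(\psi,X_j\psi)$, we obtain the identity
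\[
P_j=\int RY_j-2\as\int R\,(g_j,Z)-2\int(DR,\partial_jZ).
\]
Take the component in the direction $e=P/|P|$. We have $|k\cdot e|\le\om$,
$\|\om^{-1/2}g_e\|^2=\kappa$ and $\int\|\om^{1/2}DR\|^2\le\tf_P[\psi]$. Hence the
Schwarz inequality yields
\[
P^2\le J\Big(1+4\big(\sqrt{\kappa\al}+\sqrt{\tf_P[\psi]}\big)^2\Big).
\]
Insert $J\le\tf_P[\psi]-\Sigma$ and let $\tf_P[\psi]\to E(P)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(a)]
Let $F(|P|)=(E(P)-\Sigma)/P^2$. Since $\Phi$ is real,
$\tf_P[\Phi]=\Sigma+P^2$, so $F\le1$. Fix $s>0$ and put $n=\lceil s/|P|\rceil$. By
\eqref{sub} and continuity, $F(|P|)\ge F(n|P|)\to F(s)$ as $P\to0$. Thus $F$ has
a limit at $0$, and this limit equals $\sup F$. This gives the second inequality
in \eqref{disp} and $\mu\ge1$. The upper bound on $\mu$ follows from the first
inequality as $P\to0$.
\end{proof}

\subsection{A priori estimates}

\begin{lem}\label{l2}
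For $\al\ge1$ we have $\Sigma\le3\sqrt{\nu\al}+C\al^{2/5}$.
\end{lem}

\begin{proof}
We use a product state $u(x)\psi$ for the original operator $T$, as in \cite{LL}.
Here $A(x)$ is a multiplication operator. Let $u$ be real, normalized and
supported in $|x|\le\ell=\al^{-1/5}$, with $\|\nabla u\|^2\le C\ell^{-2}$. Let
$\psi$ be the normalized multiple of
\[
\exp\Big(-s_0\sum_j\vp(g_j)^2-s_1\sum_{j,l}\vp(\partial_jg_l)^2\Big),\qquad
s_0=\tfrac12\sqrt{\al/\nu},\quad s_1=\al^{2/5}.
\]
With the weight $\psi^2$ the field is again centered Gaussian, with a smaller
covariance. The variance of $\vp(g_j)$ is at most $1/(4s_0)$, and that of
$\vp(\partial_jg_l)$ is at most $1/(4s_1)$. Computing $D\psi$ and using parity we
find $(\psi,H_f\psi)\le3s_0\nu+Cs_1$. By Taylor's formula, for $|x|\le\ell$,
\[
\|A(x)\psi\|\le\Big(\frac3{4s_0}\Big)^{1/2}+C\big(\ell s_1^{-1/2}+\ell^2\big).
\]
The term $p\cdot A$ does not contribute, since $u\psi$ is real. So the energy is
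at most $3s_0\nu+3\al/(4s_0)+C\al^{2/5}$, which is the claim.
\end{proof}

We return to the representation \eqref{form}. Let $F$ be a bounded Lipschitz
function of finitely many $\vp(f)$ with regular $f$. These variables and the
$\vp(\partial_jf)$ are bounded relative to $H_f^{1/2}$, so multiplication by $F$
preserves $\Q$. Testing $T_0\Phi=\Sigma\Phi$ with $|F|^2\Phi$ gives
\begin{equation}\label{gsr}
\tf_P[F\Phi]-\Sigma\|F\Phi\|^2
=\Big\langle\sum_j|(X_j+iP_j)F|^2+\|\om^{1/2}DF\|^2\Big\rangle .
\end{equation}
We introduce scaled variables by
\[
\eps=(\nu\al)^{-1/4},\qquad z(f)=\tfrac12\eps\sqrt\nu\,\vp(f),\qquad
w_j=\om g_j/\nu,\qquad y_j=z(w_j).
\]
Then $(g_i,w_j)=\delta_{ij}$, and \eqref{X} becomes
\begin{equation}\label{Xz}
X_jz(f)=\eps^{-1}(g_j,f)+z(\partial_jf),\qquad Dz(f)=\tfrac12\eps\sqrt\nu\,f .
\end{equation}
Let $d\gamma=\pi^{-3/2}e^{-|y|^2}dy$ on $\R^3$.

\begin{lem}\label{l3}
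{\rm(i)} For regular $f$ and every $n$, the moment $\av{z(f)^{2n}}$ is bounded
uniformly in $\al\ge\al_0$, for any $\al_0>0$.

{\rm(ii)} As $\al\to\infty$, the expectation of any fixed polynomial in variables
$z(f)$, with $f$ regular, converges. The limit is obtained by replacing each
$z(f)$ by $\sum_j(g_j,f)y_j$ and integrating over $y$ with respect to $\gamma$.

{\rm(iii)} $\Sigma\ge3\sqrt{\nu\al}-C$.
\end{lem}

\begin{proof}
(i) Let $m_n$ be the supremum of $\av{z(f)^{2n}}$ over all regular $f$ with
$\|\om^{-1/2}f\|\le1$. This class is invariant under $\la^{-1}\partial_j$. For such
$f$, \eqref{hf} gives $z(f)^2\le\nu\eps^2H_f+C$. By Lemma \ref{l2}, $\eps^2\Sigma$
is bounded for $\al\ge\al_0$. Apply \eqref{gsr} with $P=0$ and with $F$ the $n$-th
power of $z(f)$ truncated at a finite level. Using \eqref{Xz} we get
\[
\av{F^2z(f)^2}\le C\av{F^2}
+Cn^2\Big\langle z(f)^{2n-2}\Big(1+\sum_jz(\partial_jf)^2\Big)\Big\rangle ,
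\]
where the last term is absent for $n=0$. Removing the truncation and using
H\"older's inequality, we find $m_{n+1}\le C_n(1+m_n)$. Since $m_0=1$, (i) follows.

By (i) and a cutoff argument, $F\Phi\in\Q$ and \eqref{gsr} remain true for smooth
$F$ which, together with their gradient, are polynomially bounded.

(ii), (iii) Since $L_j$ is skew-symmetric, every real polynomial $F$ satisfies
\begin{equation}\label{ibp}
2(L_j\Phi,F\Phi)=-\av{X_jF}.
\end{equation}
As $\sum_j\partial_jw_j=0$, we have $\sum_jX_jy_j=3/\eps$. Hence
\[
\sum_j\|(\eps L_j+y_j)\Phi\|^2=\eps^2\sum_j\|L_j\Phi\|^2+\av{|y|^2}-3 .
\]
Given a regular $f$, put $f^\perp=f-\sum_j(g_j,f)w_j$. We apply \eqref{hf} to the
functions $\sqrt\nu\,w_j$ and, if $f^\perp\ne0$, a multiple of $f^\perp$. This gives
$\eps^2H_f\ge|y|^2+c\,z(f^\perp)^2-C\eps^2$ with $c>0$. Altogether
\[
\sum_j\|(\eps L_j+y_j)\Phi\|^2+c\av{z(f^\perp)^2}\le\eps^2\Sigma-3+C\eps^2 .
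\]
This proves (iii). By Lemma \ref{l2} the right side tends to zero. So
$z(f^\perp)\to0$ in $L^2(\Phi^2)$, and by (i) and H\"older's inequality we may
replace $z(f)$ by $\sum_j(g_j,f)y_j$. Finally, for a polynomial $F(y)$,
\eqref{ibp} and \eqref{Xz} give
\[
\Big\langle 2y_jF-\frac{\partial F}{\partial y_j}\Big\rangle
=2\big((\eps L_j+y_j)\Phi,F\Phi\big)+O(\eps)\to0 .
\]
By induction on the degree, the moments of $y$ converge to those of $\gamma$.
\end{proof}

Lemmas \ref{l2} and \ref{l3} prove the statement about $\Sigma$ in Theorem
\ref{t1}(b). In both of the remaining bounds the vector field
\begin{equation}\label{be}
\bb_e(y)=(e\cdot y)\,y+(1-|y|^2)\,e,\qquad |e|=1,
\end{equation}
plays a role. From $\int|y|^4d\gamma=\frac{15}4$ and
$\int|y|^2(e\cdot y)^2d\gamma=\frac54$ one finds
$\int|\bb_e|^2d\gamma=\frac32$.

\subsection{Upper bound}

We use trial states $e^{iP\cdot K}\Phi$, where $x+K$ should be thought of as the
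center of the photon cloud. States of this form, with a different $K$, were used
for large $\la$ in \cite{F2}.

\begin{lem}\label{l4}
For every $\delta>0$ there is a vector $K=(K_1,K_2,K_3)$ of real polynomials in
the field, depending on $\al$, such that $\av{|K|^2}\to0$ as $\al\to\infty$ and,
for large $\al$,
\[
\tf_P[e^{iP\cdot K}\Phi]-\Sigma\le(1+\delta)\frac{P^2}{M\al}\qquad
\text{for all }P .
\]
\end{lem}

\begin{proof}
Let $H$ be a bounded real function on $[0,\la]$ with $(g_1,H(\om)g_1)=1$. Put
$h_e=H(\om)g_e$ and $\sigma=(g_1,\om^2h_1)$. We define $K$ by
\[
e\cdot K=-\eps z(h_e)+\eps^2\sum_ly_l\,z(\partial_lh_e)+\eps^3\theta_e(y),\qquad
\theta_e(y)=\sigma\,(e\cdot y)\Big(\frac{|y|^2}{15}-\frac16\Big).
\]
Lemma \ref{l3}(i) gives $\av{|K|^2}=O(\eps^2)$. By \eqref{gsr}, the left side of
the claim is the quadratic form
\[
\Gamma(P)=\Big\langle\sum_j\big(P_j+X_j(P\cdot K)\big)^2
+\|\om^{1/2}D(P\cdot K)\|^2\Big\rangle .
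\]
Let $|e|=1$. We have $(g_j,h_e)=e_j$, and $(g_j,\partial_lh_e)=0$ by parity. When
we apply \eqref{Xz}, the terms of order $1$ and $\eps$ cancel:
\[
e_j+X_j(e\cdot K)=\eps^2\Big[\sum_lz(\partial_jw_l)z(\partial_lh_e)
+\sum_ly_l\,z(\partial_j\partial_lh_e)+\frac{\partial\theta_e}{\partial y_j}\Big]
+O(\eps^3).
\]
Also $D(e\cdot K)=-\frac12\eps^2\sqrt\nu\,h_e+O(\eps^3)$. The remainders are
measured in $L^2(\Phi^2)$.

We now make the substitution of Lemma \ref{l3}(ii). The first sum in the bracket
disappears by parity. Averaging over the direction of $k$ gives
\[
(g_m,\partial_j\partial_lh_e)=-\frac\sigma{10}
\big(4\delta_{jl}e_m-\delta_{jm}e_l-\delta_{lm}e_j\big).
\]
So the bracket becomes the $j$-th component of
\[
-\frac\sigma{10}\big(3(e\cdot y)y-|y|^2e\big)+\nabla\theta_e=-\frac\sigma6\,\bb_e .
\]
Since $\al\eps^4=1/\nu$, we conclude that
\begin{equation}\label{lim}
\lim_{\al\to\infty}\al\,\Gamma(e)=\frac14\Big(\|\om^{1/2}h_1\|^2
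+\frac{\sigma^2}{6\nu}\Big).
\end{equation}
The convergence is uniform in $e$, because $\Gamma$ is a quadratic form on $\R^3$.

For $H=\frac4M(\om^{-1}-\lambda_*\om)$, \eqref{M} gives $(g_1,Hg_1)=1$ and
$\sigma=24\lambda_*\nu/M$, and the right side of \eqref{lim} equals $1/M$. This
$H$ is unbounded. Cutting it off near $\om=0$ and renormalizing changes the right
side of \eqref{lim} by an arbitrarily small amount.
\end{proof}

This proves the upper bound in \eqref{sharp}.

\subsection{Lower bound}

We fix the velocity instead of the momentum, as is done for the polaron in
\cite{BS}.

\begin{lem}\label{l5}
For every $\delta>0$ there is $r>0$ such that for large $\al$ and
$|v|\le r\al^{-1/4}$
\[
T-v\cdot(p+P_f)\ge3\sqrt{\nu\al}-(1+\delta)\tfrac14M\al v^2-C\al^{2/5}.
\]
\end{lem}

\begin{proof}
We work with the original operator $T$. Put $\tau=\al^{-1/10}$, $\ell=\tau^2$,
and $v=|v|e$ with $|e|=1$. We may assume $r\le1$, so that $|v|\le\tau$.

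\emph{Step 1: localizing the particle.} Write
$v\cdot p=v\cdot(p+\as A)-\as\,v\cdot A$ and use $|v\cdot P_f|\le\tau H_f$. Then
\[
T-v\cdot(p+P_f)\ge(1-\tau)T+\as\,v\cdot A(x)-1 .
\]
An IMS localization in $x$ to balls of radius $\ell$ costs
$C\ell^{-2}=C\al^{2/5}$. By translation invariance it suffices to consider
normalized $\Psi$ supported in $|x|\le\ell$. Let $\tilde A(x)$ be the Taylor
polynomial of degree two of $A(x)$ at $0$. With $n_\Psi=(\Psi,(H_f+1)\Psi)$ we have
\[
\al\|(A-\tilde A)\Psi\|^2\le C\al\ell^6n_\Psi=C\tau^2n_\Psi
\]
and
\[
\as\,|v|\,\|(A(x)-A(0))\Psi\|\le C\al^{1/4}\ell\,n_\Psi^{1/2}
\le C\tau n_\Psi+C\al^{1/5}.
\]
By the Schwarz inequality we are reduced, up to an error $C\al^{2/5}$, to
\begin{equation}\label{red1}
(1-C\tau)\big[(p+\as\tilde A(x))^2+H_f\big]+\as\,\vp(g_v)
\qquad\text{on }|x|\le\ell .
\end{equation}

\emph{Step 2: reduction to an oscillator.} Let $S$ be the real span of the
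functions $w_j$, $g_j$, $\partial_lg_j$ and $\partial_l\partial_mg_j$. Choose a
basis $(f_n)$ of $S$ as in \eqref{hf}, with $f_j=\sqrt\nu\,w_j$ for $j\le3$. We
represent the modes in $S$ on $L^2(S^*)$ with Lebesgue measure, so that $\vp(f)$
is multiplication by $\xi(f)$, $\xi\in S^*$. Put $|\xi|^2=\sum_n\xi(f_n)^2$. Then
$|\xi(f)|\le|\xi|\,\|\om^{-1/2}f\|$ for $f\in S$.

For $t\in\R^3$ let $\xi_t=\sum_jt_j(w_j,\cdot\,)\in S^*$. Since
$[\vp(f),\Pi(f')]=2i(f,f')$, the operator $\frac14\sum_{j\le3}\Pi(f_j)^2$ acts as
$-\nu\Delta_t$ on each affine space $\{\xi+\xi_t:t\in\R^3\}$. By \eqref{hf} we may
replace $H_f$ in \eqref{red1} by $\frac14|\xi|^2-\nu\Delta_t-C$. The resulting
operator acts on each of these affine spaces separately.

The operator $\tilde A(x)$ is now multiplication by a divergence-free polynomial
$\bA_\xi(x)$, which is linear in $\xi$. By parity,
$\bA_{\xi_t}(x)=t+O(|t||x|^2)$. A second IMS localization, in $t$ and to balls of
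radius one, costs $O(1)$. Call the center of such a ball $\xi$. For $|t|\le1$ and
$|x|\le\ell$ we have
\[
\bA_{\xi+\xi_t}(x)=\bA_\xi(x)+t+O(\ell^2),\qquad
|\xi+\xi_t|^2\ge(1-\tau)|\xi|^2-C/\tau,
\]
and $\as\,|\xi_t(g_v)|\le\al^{1/4}$. Dropping the term $O(\ell^2)$ costs a factor
$1-\tau$ and an error $C\al\ell^4/\tau=C\al^{3/10}$. It therefore suffices to
bound from below, uniformly in $\xi\in S^*$, the number
\begin{equation}\label{red2}
(1-C\tau)\big[\infspec h_\xi+\tfrac14|\xi|^2\big]+\as\,|v|\,\xi(g_e),
\end{equation}
where $h_\xi=(p+\as\,t+\as\,\bA_\xi(x))^2-\nu\Delta_t$ on $L^2(\R^6)$.

Conjugation with $e^{i\as\,t\cdot x}$ and a Fourier transform in $t$ turn $h_\xi$
into a direct integral, over $x_0\in\R^3$, of
$(p+\as\,\bA_\xi)^2+\nu\al|x-x_0|^2$. With $x=x_0+\eps y$ this operator is
\[
\eps^{-2}\big[(-i\nabla_y+\ba)^2+|y|^2\big],\qquad
\ba(y)=\eps\as\,\bA_\xi(x_0+\eps y).
\]
The second derivatives of $\ba$ are constant, with $|\nabla^2\ba|\le C\eps|\xi|$
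and $e\cdot\Delta\ba=-\eps\nu^{-1/2}\xi(\om^2g_e)$.

\emph{Step 3: minimizing over $\xi$.} We apply Lemma \ref{l7} of the Appendix. It
gives $\infspec h_\xi\ge3\eps^{-2}$ for all $\xi$. It also gives, for each
$\delta'>0$, an $\eta>0$ such that
\[
\infspec h_\xi\ge3\eps^{-2}+\frac{\xi(\om^2g_e)^2}{24\nu}-\frac{\delta'}4|\xi|^2
\qquad\text{if }\eps|\xi|\le\eta .
\]
Note that $\tau\eps^{-2}=O(\al^{2/5})$. If $\eps|\xi|>\eta$ and $r$ is small
enough, then $\as\,|v|\,|\xi(g_e)|\le|\xi|^2/8$, so \eqref{red2} is at least
$3\eps^{-2}-C\al^{2/5}$.

If $\eps|\xi|\le\eta$, put $\vartheta=(1-C\tau)(1-\delta')$ and write
$g_e=(g_e-\lambda_*\om^2g_e)+\lambda_*\om^2g_e$. Completing two squares gives
\begin{multline*}
\vartheta\Big(\frac{|\xi|^2}4+\frac{\xi(\om^2g_e)^2}{24\nu}\Big)
+\as\,|v|\,\xi(g_e)\\
\ge-\frac{\al v^2}\vartheta\Big(\|\om^{-1/2}(g_e-\lambda_*\om^2g_e)\|^2
+6\nu\lambda_*^2\Big)=-\frac{M\al v^2}{4\vartheta},
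\end{multline*}
by \eqref{M}. For small $\delta'$ and large $\al$ we have
$1/\vartheta\le1+\delta$.
\end{proof}

In the fiber with total momentum $P$, Lemma \ref{l5} bounds $E(P)-v\cdot P$ from
below. We choose $v=2P/((1+\delta)M\al)$ and use Lemma \ref{l2}. With $r'=rM/2$
this gives
\[
E(P)-\Sigma\ge\frac{P^2}{(1+\delta)M\al}-C\al^{2/5}\qquad
\text{for }|P|\le r'\al^{3/4}.
\]
In the shell $\frac12r'\al^{3/4}\le|P|\le r'\al^{3/4}$ the first term has order
$\al^{1/2}$. So the lower bound in \eqref{sharp} holds in this shell for large
$\al$. Every smaller $P\neq0$ has an integer multiple in the shell, and
\eqref{sub} carries the bound over to $P$ without loss. Letting $P\to0$ in
\eqref{sharp} gives $\mu(\al)/\al\to M$. This completes the proof of Theorem
\ref{t1}. \qed

\section{PROOF OF THEOREM \ref{t2}}

Let $\qf$ be the quadratic form of $T-\Sigma$, and define
\begin{equation}\label{bc}
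\be_c=\inf\frac{\qf[\Psi]}{(\Psi,W\Psi)},
\end{equation}
where $\Psi$ runs over the form domain with $W\Psi\neq0$. For $\be>\be_c$ we have
$\infspec{\bf H}_\be<\Sigma$, so there is a ground state by (I). For
$0\le\be\le\be_c$ we have $\infspec{\bf H}_\be=\Sigma$.

We conjugate with $i^Ne^{iP_f\cdot x}$. This changes neither $W$ nor the norm
$\|\Psi(x)\|$ in $\F$, and the form of $T$ becomes $\int\tf_P[\hat\Psi(P)]\,dP$.
The diamagnetic inequality reads
\begin{equation}\label{dia}
\int\big|\nabla\|\Psi(x)\|\big|^2dx\le(\Psi,T\Psi).
\end{equation}

\subsection{No ground state at or below the threshold}

Suppose that $0\le\be\le\be_c$ and that $\Psi$ is a ground state of
${\bf H}_\be$. In the $x$ variable the form of $T$ is \eqref{form} with $iP_j$
replaced by $\partial/\partial x_j$, integrated over $x$. As in \eqref{split}, it
does not increase when we pass to the pointwise absolute value. So we may assume
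$\Psi\ge0$.

By \eqref{dia}, $\|\Psi(\cdot)\|\in H^1\subset L^3$. Hence $\Theta=\be W\Psi$ lies
in $L^1(\R^3;\F)$, and $\hat\Theta$ is continuous. The eigenvalue equation says
that
\[
(T_P-\Sigma)\hat\Psi(P)=\hat\Theta(P)\qquad\text{for almost every }P .
\]
By \eqref{disp}, $T_P-\Sigma$ is invertible for $P\ne0$, so $\Theta\ne0$. Since
$\Theta\ge0$ and $\Phi>0$, the number $c=(\Phi,\hat\Theta(0))$ is positive.

Choose $\delta>0$ with $\delta\|\hat\Theta(0)\|\le c/4$. Let $Q_P$ be the spectral
projection of $T_P-\Sigma$ onto $[0,P^2/\delta^2]$. From $\tf_P[\Phi]-\Sigma=P^2$
we get $\|(1-Q_P)\Phi\|\le\delta$. So for almost every small $P$
\[
\frac c2\le\big|(Q_P\Phi,\hat\Theta(P))\big|
\le\frac{P^2}{\delta^2}\,\|\hat\Psi(P)\| .
\]
This contradicts $\hat\Psi\in L^2$. Thus ${\bf H}_\be$ has a ground state exactly
when $\be>\be_c$.

\subsection{Lower bounds on the threshold}

We use a Birman-Schwinger argument, as \cite{HSS} do in the dipole approximation.
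Here it combines \eqref{dia} at high energies with Theorem \ref{t1} at low
energies.

\begin{lem}\label{l6}
Let $b_1,b_2,\lambda\ge0$, and assume that for all $P\ne0$ and $t\ge E(P)$
\begin{equation}\label{hyp}
\frac1{t-\Sigma}\le\frac{b_1}{t+\lambda}+\frac{b_1\lambda}{P^2(P^2+\lambda)}
+\frac{b_2}{P^2}.
\end{equation}
Then $\be_c\ge\be_0/(b_1+b_2)$.
\end{lem}

\begin{proof}
Let $\Theta$ be a vector with $\rho=\|\Theta(\cdot)\|\in L^2\cap L^{6/5}$. The
formula
\[
(\Theta,(T+\lambda)^{-1}\Theta)=\sup_\Psi\big\{2\operatorname{Re}(\Theta,\Psi)
-(\Psi,(T+\lambda)\Psi)\big\}
\]
and \eqref{dia} show that this number is at most $(\rho,(p^2+\lambda)^{-1}\rho)$.
The last two terms of \eqref{hyp} are the symbol of
$(b_1+b_2)p^{-2}-b_1(p^2+\lambda)^{-1}$. This operator has a nonnegative integral
kernel, so its expectation in $\Theta$ is at most its expectation in $\rho$.
Applying \eqref{hyp} in each fiber we obtain
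\[
(\Theta,(T-\Sigma)^{-1}\Theta)\le(b_1+b_2)(\rho,p^{-2}\rho).
\]
Now take $\Theta=W_n\Psi$, with $W_n=\min(W,n)$ and $\Psi$ in the form domain. By
\eqref{b0} and duality, $(\rho,p^{-2}\rho)\le\be_0^{-1}(\Psi,W_n\Psi)$. Therefore
\[
(\Psi,W_n\Psi)^2\le\qf[\Psi]\,(\Theta,(T-\Sigma)^{-1}\Theta)
\le\frac{b_1+b_2}{\be_0}\,\qf[\Psi]\,(\Psi,W_n\Psi).
\]
Let $n\to\infty$.
\end{proof}

To prove the lower bound in \eqref{bounds}, note that $\Sigma>0$, because the
vacuum is not annihilated by $A(0)$. Take $b_1=1$ and $\lambda=\frac14\sqrt\Sigma$.
Put $s=\Sigma+\lambda$, $d=E(P)-\Sigma$ and $m=8(\kappa\al+\Sigma+d)$. By
\eqref{disp}, $P^2\le(1+m)d$. For $t\ge E(P)$ we get
\begin{multline*}
P^2\Big(\frac1{t-\Sigma}-\frac1{t+\lambda}\Big)-\frac\lambda{P^2+\lambda}
\le\frac{(1+m)s}{d+s}-\frac\lambda{(1+m)(d+s)}\\
\le\frac{\Sigma+2ms}{d+s}\le\frac\Sigma\lambda+16\kappa\al+16s .
\end{multline*}
So \eqref{hyp} holds with $b_2=8\sqrt\Sigma+16\Sigma+16\kappa\al$, as required.

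For large $\al$ we take instead $\lambda=0$, $b_1=1+\Sigma$ and
$b_2=M\al/(1-\delta)$. If $t\ge\Sigma+1$, then $1/(t-\Sigma)\le b_1/t$. If
$t<\Sigma+1$, then $E(P)<\Sigma+1$, and \eqref{disp} gives $|P|\le C\as$. So
\eqref{sharp} applies, and $1/(t-\Sigma)\le b_2/P^2$. Since $b_1=O(\as)$ and
$\delta$ is arbitrary, Lemma \ref{l6} yields
\begin{equation}\label{liminf}
\liminf_{\al\to\infty}\al\be_c\ge\be_0/M .
\end{equation}

\subsection{Upper bounds on the threshold}

Let $u\in C_0^\infty(\R^3)$ be real, let $K$ be as in Lemma \ref{l4}, and put
$\Psi(x)=u(x+K)\Phi$. Then $\hat\Psi(P)=\hat u(P)e^{iP\cdot K}\Phi$, so
\[
\qf[\Psi]\le\frac{1+\delta}{M\al}\|\nabla u\|^2,\qquad
(\Psi,W\Psi)=\int W(x)\av{u(x+K)^2}\,dx .
\]
Since $\av{|K|^2}\to0$, Fatou's lemma gives
$\liminf_{\al\to\infty}(\Psi,W\Psi)\ge\int Wu^2$. We insert this in \eqref{bc},
optimize over $u$, and let $\delta\to0$. The result is
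$\limsup\al\be_c\le\be_0/M$. Together with \eqref{liminf} this proves part (b).

It remains to show $\be_c<\be_0$ for each $\al>0$. By uniqueness, $\Phi$ is
rotation invariant. Hence $\av{\vp(g_l)}=0$, and the matrix
$\av{\vp(\partial_jg_l)}$ is a multiple of the identity. Its trace vanishes, so
the matrix is zero. By \eqref{X}, $\av{X_j\vp(g_l)}=2\as\,c_0\delta_{jl}$. For real
$u,w\in C_0^\infty(\R^3)$ and $s>0$ put
\[
\Psi=\Big(u+s\sum_l\vp(g_l)\frac{\partial w}{\partial x_l}\Big)\Phi .
\]
Then $(\Psi,W\Psi)\ge\int Wu^2$, and \eqref{gsr} gives
\[
\qf[\Psi]-\be_0(\Psi,W\Psi)\le\|\nabla u\|^2-\be_0\int Wu^2
+4s\as\,c_0\int\nabla u\cdot\nabla w+s^2C',
\]
where $C'$ depends on $w$ and $\al$ but not on $u$. As $W\in L^{3/2}$, the
functional $\int Wu^2$ is weakly continuous on $\dot H^1(\R^3)$. So the infimum in
\eqref{b0} is attained by some real $u_*\in\dot H^1$. Choose $w$ with
$\int\nabla u_*\cdot\nabla w<0$, then $s$ small, and finally $u$ close to $u_*$ in
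$\dot H^1$. The right side is then negative, so $\be_c<\be_0$. This completes the
proof of Theorem \ref{t2}. \qed

\appendix

\section{AUXILIARY LEMMA}

\begin{lem}\label{l7}
Let $\ba$ be a real divergence-free polynomial vector field on $\R^3$ of degree at
most two, and let $\mathcal E(\ba)=\infspec\{(-i\nabla+\ba)^2+|y|^2\}$. Then
$\mathcal E(\ba)\ge3$. For every $\delta>0$ there is $\eta>0$ such that
\[
\mathcal E(\ba)\ge3+\tfrac1{24}|\Delta\ba|^2-\delta|\nabla^2\ba|^2
\qquad\text{whenever }|\nabla^2\ba|\le\eta .
\]
\end{lem}

No assumption is made on the size of the linear part of $\ba$.

\begin{proof}
Factoring out the ground state of the oscillator shows that $\mathcal E(\ba)-3$
is the infimum of
\[
I_\ba[F]=\int|(\nabla+i\ba)F|^2d\gamma
\]
over $F\in C_0^\infty$ normalized in $L^2(\gamma)$. This gives the first claim.

If the second claim fails, there are $\ba_n$ with $s_n=|\nabla^2\ba_n|\to0$ and
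normalized $F_n$ with
\[
I_{\ba_n}[F_n]<\tfrac1{24}|\Delta\ba_n|^2-\delta s_n^2 .
\]
In particular $s_n>0$ and $I_{\ba_n}[F_n]=O(s_n^2)$. After a gauge transformation
we may assume $\ba_n(0)=0$. Let $\bc_n$ be the quadratic part of $\ba_n$, so that
$\ba_n(y)+\ba_n(-y)=2\bc_n(y)$.

We remove the linear part by a reflection. Put $\tilde F_n(y)=\overline{F_n(-y)}$
and
\[
G_n=\frac{F_n\tilde F_n}{\max(|F_n|,|\tilde F_n|)},
\]
with $G_n=0$ where both factors vanish. This is a Lipschitz function. Where
$|F_n|\le|\tilde F_n|\ne0$ it equals $F_n\tilde F_n/|\tilde F_n|$, and
symmetrically in the opposite case. The product rule therefore gives, almost
everywhere,
\[
|(\nabla+2i\bc_n)G_n|(y)\le|(\nabla+i\ba_n)F_n|(y)+|(\nabla+i\ba_n)F_n|(-y).
\]
Hence $I_{2\bc_n}[G_n]\le4I_{\ba_n}[F_n]$. By the diamagnetic inequality and the
Poincar\'e inequality for $\gamma$, $|F_n|\to1$ in $L^2(\gamma)$. The same then
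holds for $|G_n|=\min(|F_n|,|\tilde F_n|)$.

It follows that $\nabla G_n=O(s_n)$ in $L^2$ of each ball. Let $m_n$ be the mean
of $G_n$ over the unit ball. Then $G_n-m_n=O(s_n)$ in $H^1$ of each ball, and
after multiplying $G_n$ by a constant phase we have $m_n\to1$. Along a
subsequence, $\bc_n/s_n\to\bc$ and $(G_n-m_n)/(2s_n)\to G$ weakly in
$H^1_{\rm loc}$. With $u=\Im G$, weak lower semicontinuity gives
\begin{equation}\label{contra}
\int|\nabla u+\bc|^2d\gamma\le\liminf_n\frac{I_{2\bc_n}[G_n]}{4s_n^2}
\le\tfrac1{24}|\Delta\bc|^2-\delta .
\end{equation}

On the other hand, the field \eqref{be} satisfies
\[
2e^{-|y|^2}\bb_e=\curl\big(e^{-|y|^2}\,e\times y\big).
\]
Since $\nabla u\in L^2(\gamma)$, we can insert a cutoff inside the curl and remove
it afterwards. This shows $\int\bb_e\cdot\nabla u\,d\gamma=0$. Moreover
\[
\int\bb_e\cdot\bc\,d\gamma=\frac12\int\curl\bc\cdot(e\times y)\,d\gamma
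=\frac14\,e\cdot\curl\curl\bc=-\frac14\,e\cdot\Delta\bc .
\]
Choose $e$ parallel to $\Delta\bc$. The Schwarz inequality and
$\int|\bb_e|^2d\gamma=\frac32$ give
$\int|\nabla u+\bc|^2d\gamma\ge\frac1{24}|\Delta\bc|^2$, which contradicts
\eqref{contra}.
\end{proof}

\end{document}
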